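\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mcg}{\mathrm{Mod}}
\newcommand{\ml}{\mathcal{ML}}
\newcommand{\pml}{\mathcal{PML}}
\newcommand{\pt}{\mathcal{P}^1\mathcal{T}}
\newcommand{\pum}{\mathcal{P}^1\mathcal{M}}
\newcommand{\qt}{\mathcal{QT}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\sQ}{\mathsf{Q}}

\begin{document}

\title{Orbit rigidity of Thurston's earthquake flow}
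\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the continuous orbifold maps that send earthquake orbits into earthquake orbits, from any finite cover of the bundle of measured geodesic laminations over the moduli space of genus $g$ to the corresponding bundle in genus $h$. For all $g,h\geq 2$, such a map either takes values in a single orbit or, up to sliding along orbits, is the pullback under a covering of surfaces. The map need not be injective or surjective, and it need not respect time. We deduce that every self orbit equivalence of the earthquake flow fixes each orbit up to mirror symmetry, with no orbifold hypothesis. This strengthens the theorem of Arana-Herrera and Wright on the normalizer of the flow.
\end{abstract}

\maketitle

\thispagestyle{empty}

\tableofcontents

\section{Introduction}

\subsection*{Context.} Let $S_g$ be a closed oriented surface of genus $g\geq 2$. A point of $\pt_g$ is a marked hyperbolic surface $X\in\cT_g$ together with a measured geodesic lamination $\lambda$ of length one. Thurston's earthquake flow $\{E_t\}_{t\in\bR}$ shears $X$ along $\lambda$, and it descends to the bundle $\pum_g=\pt_g/\mcg_g$ over moduli space. Mirzakhani proved that this flow is measurably conjugate to the Teichm\"uller horocycle flow, and hence ergodic \cite{Mir08}. Calderon and Farre extended her conjugacy to a bijection and studied its continuity \cite{CF24,CF24b}.

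As a measurable flow, the earthquake flow can therefore be renormalized. Arana-Herrera and Wright discovered that it has very few continuous symmetries \cite{AHW}. To state their result, let $J$ be the \emph{mirror involution} of $\pum_g$, which is induced by any orientation reversing homeomorphism of $S_g$. It exchanges left and right earthquakes, so $J\circ E_t=E_{-t}\circ J$.

\begin{theorem}[Arana-Herrera--Wright]\label{theo:AHW}
Let $F$ be an orbifold automorphism of $\pum_g$, and suppose there is a constant $c\neq0$ with $F\circ E_t=E_{ct}\circ F$ for all $t$. Then $F=E_{s}$ or $F=E_{s}\circ J$ for some $s\in\bR$.
\end{theorem}

See Remark \ref{rem:mirror} for the role of $J$. The theorem assumes that $F$ is linear in time, that it is invertible, that its source and target agree, and that it respects the orbifold structure. In this paper we remove the first three hypotheses simultaneously. For homeomorphisms we also remove the fourth.

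\subsection*{No orbit equivalences.} We first state what our main result gives for homeomorphisms. The partition into orbits is already rigid.

\begin{theorem}\label{theo:homeo}
Let $F$ be a homeomorphism of the topological space $\pum_g$ that sends each earthquake orbit into an earthquake orbit. Then there is a continuous function $\sigma\colon\pum_g\to\bR$ such that either $F(x)=E_{\sigma(x)}(x)$ for all $x$, or $F(x)=E_{\sigma(x)}(Jx)$ for all $x$.
\end{theorem}

\begin{corollary}\label{cor:normalizer}
The normalizer of the earthquake flow in the group of all homeomorphisms of $\pum_g$ is $\{E_t\}_{t\in\bR}\rtimes\langle J\rangle$.
\end{corollary}

Theorem \ref{theo:homeo} is a counterpart of Marcus's theorem that the horocycle flow of a closed hyperbolic surface, taken up to topological orbit equivalence, determines the surface \cite{Mar83}.

\subsection*{Orbit maps.} Let $g,h\geq2$. We call a continuous map $F\colon\pt_g\to\pt_h$ an \emph{orbit map} if it sends each earthquake orbit into an earthquake orbit and is equivariant with respect to some homomorphism $\rho\colon\Gamma\to\mcg_h$, where $\Gamma\subseteq\mcg_g$ has finite index. Nothing is assumed about $\rho$, and $F$ may fold or collapse orbits. Orbit maps are the lifts of the continuous orbifold maps from finite covers of $\pum_g$ to $\pum_h$ that send orbits into orbits. (If the target is replaced by a finite cover that is a manifold, then every continuous map has such a lift.)

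Examples come from coverings. Let $O_g=S_g$ if $g\geq3$, and let $O_2$ be the quotient of $S_2$ by the hyperelliptic involution, a sphere with six cone points of order two. Every hyperbolic structure and every measured lamination on $S_g$ descends to $O_g$. An orbifold covering $p\colon S_h\to O_g$, which we allow to reverse orientation, therefore defines a map
\[
p^*\colon\pt_g\to\pt_h,\qquad p^*(X,\lambda)=\Big(p^*X,\ \frac{g-1}{h-1}\,p^*\lambda\Big).
\]
It satisfies $p^*\circ E_t=E_{ct}\circ p^*$ with $c=\pm(h-1)/(g-1)$. The mapping classes that lift under $p$ form a subgroup of finite index, and the group of their lifts is virtually torsion free, so $p^*$ is an orbit map. Our main result says that there are essentially no others.

\begin{theorem}\label{theo:main}
Let $g,h\geq2$ and let $F\colon\pt_g\to\pt_h$ be an orbit map. Then exactly one of the following holds.
\begin{enumerate}
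\item The image of $F$ is contained in a single orbit.
\item There are an orbifold covering $p\colon S_h\to O_g$ and a continuous function $\sigma\colon\pt_g\to\bR$, invariant under a finite index subgroup of $\mcg_g$, such that
\[
F(x)=E_{\sigma(x)}(p^*x)\qquad\text{for all }x\in\pt_g.
\]
\end{enumerate}
\end{theorem}

Conversely, every map as in (2) is an orbit map. In particular, there is an orbit map whose image meets more than one orbit if and only if $g-1$ divides $h-1$. For maps that are linear in time we obtain the following.

\begin{corollary}\label{cor:semi}
If an orbit map $F\colon\pt_g\to\pt_h$ satisfies $F\circ E_t=E_{ct}\circ F$ for all $t$, where $c\neq0$, then $|c|=(h-1)/(g-1)$ and $F=E_s\circ p^*$ for some $s\in\bR$ and some orbifold covering $p\colon S_h\to O_g$.
\end{corollary}

\subsection*{A few remarks.} We add two comments on the relation with \cite{AHW}.

\begin{remark}\label{rem:mirror}
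The arXiv version of \cite{AHW} states Theorem \ref{theo:AHW} without the alternative $E_s\circ J$. Since $J$ is an orbifold automorphism in the sense used there, this alternative has to be included. It arises in \cite[\S3]{AHW}, where the diffeomorphism supplied by Ivanov's theorem may reverse orientation. We do not use Theorem \ref{theo:AHW} in our proofs.
\end{remark}

\begin{remark}
Two of our basic tools come from \cite{AHW}: closed orbits record the lengths of curves, and ergodicity forces continuous invariant functions to be constant. The other tools of that paper, namely the dimension count for minimal sets and the rigidity of automorphisms of the curve complex, need $F$ to be invertible. We produce the covering from a different source, the classification of isometric embeddings of Teichm\"uller spaces by Benirschke and Serv\'an \cite{BS}.
\end{remark}

\subsection*{Outline of the proof.} Write $F(X,\lambda)=(Y,\mu)$. After the preliminaries in Section \ref{sec:prelim}, the proof of Theorem \ref{theo:main} has five steps, one per section.
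\begin{enumerate}
\setlength{\itemsep}{5pt}
\item Closed orbits force $\rho$ to send powers of Dehn twists to multi-twists. In Proposition \ref{prop:dichotomy} we show that either $F$ takes values in one orbit or some of the twisting curves cross. In the second case we restrict attention to a subsurface $W\subseteq S_h$ that they fill.
\item In Proposition \ref{prop:Phi} we show that $\mu$ is a function $\Phi(\lambda)$ of $\lambda$ alone, up to scale, and that $\Phi$ multiplies intersection numbers by a constant.
\item We follow orbits that drift slowly past the invariant tori of multi-curves, in order to compare the surfaces $Y$ for different $\lambda$. This gives, in Proposition \ref{prop:G}, a map $G$ of Teichm\"uller spaces that respects all earthquakes. The idea of exploiting the slow divergence of nearby orbits goes back to Ratner \cite{Rat82}.
\item Using $G$, we show that $\Phi$ induces a holomorphic map of quadratic differentials, and hence an isometric embedding for the Teichm\"uller metric. This leads to the covering $p$ in Proposition \ref{prop:cover}.
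\item At this point $F$ could still differ from $p^*$ by twisting the lifts of a curve by different amounts. Proposition \ref{prop:relative} rules this out.
\end{enumerate}
To deduce Theorem \ref{theo:homeo}, we show in Appendix \ref{app:lift} that every homeomorphism of $\pum_g$ lifts to $\pt_g$.

\subsection*{Open problems.} We have removed the orbifold hypothesis only for homeomorphisms, and we treat only closed surfaces.

\begin{question}
Does every continuous map of topological spaces $\pum_g\to\pum_h$ that sends orbits into orbits lift to an orbit map?
\end{question}

\begin{problem}
Classify the orbit maps between earthquake flows of surfaces with cusps, cone points, or geodesic boundary.
\end{problem}

\section{Earthquakes and twists}\label{sec:prelim}

In this section we fix notation, recall the facts we need, and describe the length of a curve after a large twist.

Let $R$ be a closed surface of genus at least two, or a connected essential subsurface of one that is not an annulus or a pair of pants. If $R$ has boundary, then $\cT(R)$ is the Teichm\"uller space with prescribed boundary lengths and $\ml(R)$ consists of the measured laminations supported in the interior. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves. Two laminations \emph{cross} if their intersection number is positive, and they \emph{fill} if every non-zero lamination crosses one of them. A \emph{multi-curve} $P$ is a set of pairwise non-crossing curves, and $\bR^P$ is the space of real combinations of its elements.

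We write $\Eq_{t\lambda}\colon\cT(R)\to\cT(R)$ for the time $t$ earthquake along $\lambda$, and $\Eq_v$ for the Fenchel--Nielsen twist along $v\in\bR^P$. Dehn twists are oriented so that $T_\alpha X=\Eq_{\ell_\alpha(X)\alpha}X$. For $j\in\bZ^P$ we call $T^j=\prod_\alpha T_\alpha^{j_\alpha}$ a \emph{multi-twist}. We abbreviate $(X,\lambda/\ell_\lambda(X))\in\pt(R)$ to $(X,\lambda)$.

\begin{enumerate}
\setlength{\itemsep}{4pt}
\item[(F1)] Earthquakes depend continuously on all their arguments. The function $\ell_\lambda$ is real analytic and $\Eq_{t\lambda}$ is its Hamiltonian flow. In Fenchel--Nielsen coordinates, $\dot\tau_j=\partial\ell_\lambda/\partial\ell_j$ and $\dot\ell_j=-\partial\ell_\lambda/\partial\tau_j$ \cite{Ker85,Wol85}.

\item[(F2)] For a curve $c$, the function $t\mapsto\ell_c(\Eq_{t\lambda}X)$ is convex, and strictly so if $c$ crosses $\lambda$. Its derivative is the total cosine of the angles between $c$ and $\lambda$, so it is $i(c,\lambda)$-Lipschitz \cite{Ker83}. Moreover,
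\begin{equation}\label{eq:growth}
\big|\,\ell_c(\Eq_{t\lambda}X)-|t|\,i(c,\lambda)\,\big|\leq\ell_c(X).
\end{equation}
(The lower bound follows from \eqref{eq:trace} below and continuity.) Hence the earthquake flow on $\pt(R)$ is free and proper. Its orbit space is locally compact and Hausdorff, and the time between two points on the same orbit depends continuously on the points.

\item[(F3)] Let $R$ be closed. For any $X,X'\in\cT(R)$ there is $\nu\in\ml(R)$ with $X'=\Eq_\nu X$. If $\lambda$ and $\eta$ fill, then $\ell_\lambda+\ell_\eta$ has exactly one critical point \cite{Ker83,Ker92}.

\item[(F4)] If $j_k\in\bZ^P$ and $j_k/k\to x\in\bR^P$, then $T^{j_k}\lambda/k\to\sum_{\alpha\in P}|x_\alpha|\,i(\lambda,\alpha)\,\alpha$ for every $\lambda\in\ml(R)$ \cite{FLP,Iva92}.

\item[(F5)] A finite index subgroup $\Gamma\subseteq\mcg_g$ acts minimally on $\pml(S_g)$ \cite{FLP}. Every continuous function $\pt_g\to\bR$ that is invariant under $\Gamma$ and under the flow is constant. For $\Gamma=\mcg_g$ this follows from the ergodicity of a measure of full support \cite{Mir08}. In general, apply that case to the symmetric polynomials in the finitely many translates of the function, and use that $\pt_g$ is connected.

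\item[(F6)] The twist flows along curves that do not cross $P$ together act transitively on each level set of $(\ell_\alpha)_{\alpha\in P}$. To see this, complete $P$ to a pants decomposition. For each added curve $\alpha$, choose $\delta$ crossing $\alpha$ and no other pants curve. By (F1) and (F2), twisting along $\delta$ or $T_\alpha\delta$ changes $\ell_\alpha$ to first order. So the twist fields span the tangent spaces of the level set, which is connected.

\item[(F7)] Suppose a continuous map sends the parametrized integral curves of smooth vector fields $\xi_1,\xi_2$ to those of $\xi_1',\xi_2'$. By the Trotter product formula, it does the same for $\xi_1+\xi_2$ and $\xi_1'+\xi_2'$. In particular, it sends zeros of the first sum to zeros of the second.
\end{enumerate}

\begin{lemma}\label{lem:periodic}
If a mapping class preserves the orbit of $(Y,\mu)\in\pt(R)$, then some positive power of it is a multi-twist, possibly trivial. If a multi-twist $T^j$ preserves this orbit, then $\sum_b j_b\,\ell_b(Y)\,b\in\bR\mu$.
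\end{lemma}

\begin{proof}
If $\phi(Y,\mu)=E_t(Y,\mu)$ with $\ell_\mu(Y)=1$, then $\phi^kY=\Eq_{kt\mu}Y$ for all $k$. By \eqref{eq:growth}, $\ell_c(\phi^kY)/k\to|t|\,i(c,\mu)$ for every curve $c$. So $\phi$ has no pseudo-Anosov component, and a power of it is a multi-twist. If $\phi=T^j$, then (F4) gives $|t|\mu=\sum_b|j_b|\,\ell_b(Y)\,b$. Comparing the twist coordinates of $T^jY=\Eq_{t\mu}Y$ now gives $t\mu=\sum_b j_b\,\ell_b(Y)\,b$.
\end{proof}

Given a multi-curve $P$, choose Fenchel--Nielsen coordinates for a pants decomposition containing it. We write them as $(z,\tau)$, where $\tau\in\bR^P$ lists the twists along $P$, and $z$ lists all the other coordinates, including the lengths of the curves of $P$.

Let $c$ be a curve that crosses $P$ at $r\geq1$ points, lying in cyclic order on $\alpha_1,\dots,\alpha_r\in P$. Replace each arc of $c-P$ by the homotopic arc that is orthogonal to $P$ at both ends. Let $a_j(z)>0$ be the length of the arc from $\alpha_j$ to $\alpha_{j+1}$. Let $x_j$ be the signed distance along $\alpha_j$, measured in the universal cover, between the feet of the two adjacent arcs. Then $x_j-\tau_{\alpha_j}$ is an analytic function of $z$, and
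\begin{equation}\label{eq:trace}
2\cosh\frac{\ell_c}{2}=\operatorname{tr}\prod_{j=1}^r
\begin{pmatrix}e^{x_j/2}&0\\0&e^{-x_j/2}\end{pmatrix}
\begin{pmatrix}\cosh\frac{a_j}2&\sinh\frac{a_j}2\\ \sinh\frac{a_j}2&\cosh\frac{a_j}2\end{pmatrix}
=\sum_{\epsilon\in\{\pm1\}^r}C_\epsilon\,e^{\sum_j\epsilon_jx_j/2}.
\end{equation}
The coefficients $C_\epsilon=C_{-\epsilon}$ are positive and depend only on the $a_j$. We set
\[
\Lambda_c(z)=2\sum_j\log\cosh\frac{a_j}{2},\qquad H_c^\pm(z,\tau)=\Lambda_c(z)\pm\sum_jx_j.
\]
We extend these definitions linearly to weighted multi-curves $\eta$ all of whose components cross $P$. Note that $\partial H^\pm_\eta/\partial\tau_\alpha=\pm i(\eta,\alpha)$, and that all partial derivatives of $H_\eta^\pm$ depend only on $z$.

\begin{lemma}\label{lem:expansion}
Let $\eta$ be as above, fix a sign, and let $s=\min_{\alpha\in P}(\pm\tau_\alpha)\to\infty$. Then $\ell_\eta-H_\eta^\pm$ and its first derivatives are $O(e^{-s})$, locally uniformly in $z$. If $\eta$ crosses every curve of $P$, then $\ell_\eta-H^\pm_\eta$ is also bounded below by a positive multiple of $e^{-s}$.
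\end{lemma}

\begin{proof}
By symmetry, take the plus sign. Consider one component $c$. The sum in \eqref{eq:trace} equals $e^{H_c^+/2}(1+\theta)$, where $\theta$ is a positive combination of all the non-empty products of distinct factors $e^{-x_j}$. Solving for $\ell_c$ shows that $\ell_c-H_c^+$ is an analytic function of $z$ and the $e^{-x_j}$ that vanishes when all the $e^{-x_j}$ do. This gives the upper bounds. For the lower bound, write
\[
\ell_c-H^+_c=2\log(1+\theta)-2\log(1+e^{-\ell_c}).
\]
The ratio $e^{-\ell_c}/\theta$ tends to $0$ if $r\geq2$, and to $\cosh^{-2}(a_1/2)<1$ if $r=1$. So $\ell_c-H_c^+$ is comparable to $\sum_je^{-x_j}$.
\end{proof}

\begin{lemma}\label{lem:critical}
If $\eta$ and $P$ fill, then $\Lambda_\eta$ has exactly one critical point on each level set of $(\ell_\alpha)_{\alpha\in P}$ in the space of the coordinates $z$.
\end{lemma}

\begin{proof}
Every curve that does not cross $P$ is homotopic to a fixed edge path in the graph formed by $P$ and the orthogonal arcs of $\eta$. On a level set, a bound on $\Lambda_\eta$ bounds all edges of this graph, and hence the length of each such curve. So $\Lambda_\eta$ is proper on the level set.

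By \cite[Theorem 1.1]{BBFS}, every pants decomposition of a closed surface has Fenchel--Nielsen coordinates in which all length functions are convex. These coordinates are linear in shear coordinates, so they are real analytic. If $R$ has boundary, apply this to the ambient surface and freeze the coordinates that are not interior to $R$. In such coordinates
\[
\Lambda_\eta(z)=\lim_{s\to\infty}\Big(\tfrac12\ell_\eta(z,s,\dots,s)+\tfrac12\ell_\eta(z,-s,\dots,-s)-s\sum_{\alpha\in P}i(\eta,\alpha)\Big),
\]
so $\Lambda_\eta$ is convex. Its critical points on the level set are therefore its minima, which exist by properness. If there were two, then $\Lambda_\eta$ would be constant on a segment. By analyticity it would be constant on the maximal extension of this segment, contradicting properness.
\end{proof}

\section{A dichotomy from closed orbits}

From now on $S=S_g$, and $F$ is an orbit map with homomorphism $\rho\colon\Gamma\to\mcg_h$. We write $F(X,\lambda)=(Y(X,\lambda),\mu(X,\lambda))$, and we shrink $\Gamma$ whenever it is convenient.

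The twist $T_\alpha$ preserves the orbit of $(X,\alpha)$, and there are finitely many $\Gamma$-orbits of curves. So by Lemma \ref{lem:periodic} there is $m\geq2$ such that, for every curve $\alpha$, we have $T_\alpha^m\in\Gamma$ and $\rho(T^m_\alpha)$ is a multi-twist. When we shrink $\Gamma$ we replace $m$ by a multiple. Let $\Psi(\alpha)$ be the set of curves that appear in $\rho(T_\alpha^m)$ with non-zero exponent. If $\Psi(\alpha)$ is non-empty, then by Lemma \ref{lem:periodic} it is the support of $\mu(X,\alpha)$ for every $X$, and the exponents all have the same sign. Let $\Sigma=\bigcup_\alpha\Psi(\alpha)$. In this section we prove the following.

\begin{proposition}\label{prop:dichotomy}
If no two curves of $\Sigma$ cross, then the image of $F$ is contained in a single orbit.
\end{proposition}

\begin{proof}
Let $f$ be the composition of $F$ with the projection to the orbit space of $\pt_h$. We must show that $f$ is constant.

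Suppose first that $\Sigma$ is non-empty. It is finite, so we may assume that $\rho(\Gamma)$ fixes each of its curves. Choose $\alpha$ with $\rho(T_\alpha^m)=T^j\neq1$. Then $\rho(T^m_{\phi\alpha})=T^j$ for all $\phi\in\Gamma$. By Lemma \ref{lem:periodic} and the density of $\Gamma\alpha$ in $\pml(S)$, every point $(Y,\mu)$ in the image of $F$ has $\mu$ proportional to $v(Y)=\sum_bj_b\ell_b(Y)b$. The flow $Y\mapsto\Eq_{tv(Y)}Y$ commutes with $\rho(\Gamma)$, and its time one map is $T^j$. It thus induces a circle action on $\cT_h/\rho(\Gamma)$, whose quotient is locally compact and Hausdorff. By (F5), the image of $Y(X,\lambda)$ in this quotient is constant. So $f$ has countable image. The image is also connected, so it is a point.

Now suppose that $\Sigma$ is empty, so that $f$ is invariant under every $T_\alpha^m$. Fix $X$ and a pants decomposition $P$. Let $\lambda\in\bR_{>0}^P$ be such that the numbers $\lambda_\alpha/\ell_\alpha(X)$ are rationally independent. By Kronecker's theorem, the subgroup
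\begin{equation}\label{eq:kronecker}
\bR\lambda+\sum_{\alpha\in P}m\bZ\,\ell_\alpha(X)\,\alpha
\end{equation}
is dense in $\bR^P$. We have $f(\Eq_vX,\lambda)=f(X,\lambda)$ for $v$ in this subgroup. By continuity the same holds for all $v\in\bR^P$, and then for all non-zero $\lambda\in\bR_{\geq0}^P$. It follows from (F6) that, for each curve $\beta$, there is a function $f_\beta$ with $f(X,\beta)=f_\beta(\ell_\beta(X))$.

Let $\eta$ be a curve crossing $\beta$, and let $X_s=\Eq_{s\beta}X$. Choose $k=k(s)\in m\bZ$ so that $T_\beta^{-k}X_s$ stays in a compact set. As $s\to\infty$, the curves $T_\beta^{-k}\eta$ converge projectively to $\beta$, so
\[
f_\eta(\ell_\eta(X_s))=f(T_\beta^{-k}X_s,T_\beta^{-k}\eta)\to f_\beta(\ell_\beta(X)).
\]
Since $\ell_\eta(X_s)$ is continuous and tends to infinity, $f(X,\beta)=\lim_{L\to\infty}f_\eta(L)$. The right side depends neither on $X$ nor on $\beta$. Any two curves are crossed by a common curve, and curves are dense in $\pml(S)$, so $f$ is constant.
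\end{proof}

For the rest of the proof of Theorem \ref{theo:main} we assume that two curves of $\Sigma$ cross. Join two curves of $\Sigma$ by an edge when they cross. The components of this graph with more than one vertex fill disjoint connected subsurfaces of $S_h$, so there are finitely many of them. Let $W$ be one of these subsurfaces. We may assume that $\rho(\Gamma)$ preserves $W$ and each of its boundary curves. We will eventually see that $W=S_h$.

No curve of $\Sigma$ crosses $\partial W$. By minimality and continuity, no $\mu(X,\lambda)$ does. The lengths of the curves of $\partial W$ on $Y(X,\lambda)$ are therefore flow invariant, and by (F5) they are constant. The part of $\mu(X,\lambda)$ in the interior of $W$ varies continuously, because it is determined by intersection numbers with curves of $W$. Its length is flow invariant and not identically zero, so it is a positive constant. Restricting to $W$ and normalizing, we obtain a continuous equivariant map $\pt_g\to\pt(W)$ that sends orbits into orbits.

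\emph{From now on $F$, $Y$, $\mu$, $\rho$, and $\Psi$ refer to this restriction.} In particular, every non-zero lamination of $W$ crosses some $\Psi(\alpha)$.

\section{A map of measured laminations}

In this section we determine the lamination $\mu(X,\lambda)$, and we describe $F$ on the tori that are obtained by twisting along a multi-curve.

\begin{proposition}\label{prop:Phi}
The sets $\Psi(\alpha)$ are non-empty, and no two of them have a curve in common. After possibly composing $F$ with an orientation reversing mapping class, we have $\rho(T_\alpha^m)=\prod_{b\in\Psi(\alpha)}T_b^{mn_b}$ with all $n_b>0$. Moreover, there are positive numbers $D$ and $d_b$, and a continuous, homogeneous, equivariant map $\Phi\colon\ml(S)\to\ml(W)$, with the following properties.
\begin{enumerate}
\item[(a)] The lamination $\mu(X,\lambda)$ is proportional to $\Phi\lambda$, and $i(\Phi\lambda,\Phi\eta)=D\,i(\lambda,\eta)$.
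\item[(b)] For each multi-curve $P$, the map $\Phi$ is linear on $\bR^P_{\geq0}$, so it extends linearly to $\bR^P$. For each curve $\alpha$,
\[
\Phi\alpha=\sum_{b\in\Psi(\alpha)}n_bd_b\,b,\qquad\sum_{b\in\Psi(\alpha)}n_bd_b^2=D,
\]
and $i(b,\Phi\lambda)=d_b\,i(\alpha,\lambda)$ for all $b\in\Psi(\alpha)$ and $\lambda\in\ml(S)$.
\item[(c)] If $0\neq\lambda\in\bR^P_{\geq0}$, $\alpha\in P$, and $b\in\Psi(\alpha)$, then $\ell_b(Y(X,\lambda))=d_b\,\ell_\alpha(X)$.
\item[(d)] If $0\neq\lambda\in\bR^P_{\geq0}$ and $v\in\bR^P$, then $Y(\Eq_vX,\lambda)=\Eq_{\Phi v+t\Phi\lambda}Y(X,\lambda)$ for some $t\in\bR$.
\end{enumerate}
\end{proposition}

We use two results of Ivanov \cite[Chapter 7]{Iva92}: an infinite irreducible subgroup of the mapping class group of a connected surface contains a pseudo-Anosov element, and so does each of its infinite normal subgroups. Every curve of $W$ has an infinite orbit under some $\rho(T_\alpha^m)$. So we can fix $\phi_0\in\Gamma$ such that $\rho(\phi_0)$ is pseudo-Anosov on $W$.

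\begin{lemma}\label{lem:projective}
The projective class of $\mu(X,\lambda)$ does not depend on $X$, and the kernel of $\rho$ is finite.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $\Psi(\alpha)$ non-empty, and let $\lambda$ be a projective accumulation point of $\phi_0^k\alpha$ as $k\to\infty$. For every $X$, the lamination $\mu(X,\phi_0^k\alpha)$ is supported on $\rho(\phi_0)^k\Psi(\alpha)$, so it converges projectively to the attracting lamination of $\rho(\phi_0)$. Thus the first claim holds for this $\lambda$. The set of classes for which it holds is closed and $\Gamma$-invariant, so it is all of $\pml(S)$.

We obtain a continuous equivariant map $\pml(S)\to\pml(W)$. It is not constant, because its image contains crossing laminations. If the kernel of $\rho$ were infinite, this map would be invariant under a pseudo-Anosov element, and north-south dynamics would make it constant.
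\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Phi}]
Since $\ker\rho$ is finite, every $\Psi(\alpha)$ is non-empty. Two multi-twists commute exactly when their supports do not cross, and $T_\alpha^m,T_\beta^m$ generate a free group when $\alpha$ and $\beta$ cross. So $\Psi(\alpha)$ crosses $\Psi(\beta)$ if and only if $\alpha$ crosses $\beta$.

Write $\hat\lambda$ for a representative of the projective class of $\mu(X,\lambda)$. Fix a curve $\beta$, and write $\rho(T_\beta^m)=\prod_bT_b^{\pm mn_b}$ with $n_b>0$. We normalize $\hat\beta=\sum_bw_b\,b$ by requiring $\sum_bw_b^2/n_b=1$. We claim that
\begin{equation}\label{eq:star}
n_b\,i(b,\hat\lambda)=w_b\,i(\hat\beta,\hat\lambda)\qquad\text{for all }b\in\Psi(\beta)\text{ and all }\lambda\neq0.
\end{equation}
By continuity we may assume that $\lambda$ crosses $\beta$. We may also assume that $\hat\lambda$ crosses $\hat\beta$, since otherwise both sides vanish. By (F4), $T_\beta^{mk}\lambda$ converges projectively to $\beta$, and $\rho(T_\beta^{mk})\hat\lambda$ converges projectively to $\sum_bn_b\,i(b,\hat\lambda)\,b$. This sum is therefore a multiple of $\hat\beta$, and our normalization shows that the factor is $i(\hat\beta,\hat\lambda)$. This proves \eqref{eq:star}.

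In particular, if $\alpha$ crosses $\beta$, then $\Psi(\alpha)$ crosses \emph{every} curve of $\Psi(\beta)$. Given $\beta\neq\gamma$, some curve crosses exactly one of them, so $\Psi(\beta)$ and $\Psi(\gamma)$ have no curve in common. If $\beta$ and $\gamma$ do not cross, then $T_\beta^mT_\gamma^m$ preserves the orbit of $(X,\ell_\beta(X)\beta+\ell_\gamma(X)\gamma)$. By Lemma \ref{lem:periodic}, the exponents of $\rho(T_\beta^m)$ and $\rho(T_\gamma^m)$ have the same sign. The curve graph is connected, so all signs agree. Reversing orientation if necessary, we make them positive.

Let $P$ be a multi-curve, let $x\in\bR_{\geq0}^P$, and choose $j_k\in m\bZ^P$ with $j_k/k\to x$. By (F4) and \eqref{eq:star},
\begin{equation}\label{eq:limits}
\frac{T^{j_k}\lambda}{k}\to\sum_{\alpha\in P}x_\alpha\,i(\lambda,\alpha)\,\alpha,\qquad
\frac{\rho(T^{j_k})\hat\lambda}{k}\to\sum_{\alpha\in P}x_\alpha\,i(\hat\lambda,\hat\alpha)\,\hat\alpha.
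\end{equation}

We now construct $\Phi$. Call $\lambda$ \emph{generic} if $i(\lambda,\beta)>0$ and $i(\hat\lambda,\hat\beta)>0$ for every curve $\beta$. For each $\beta$ this condition is open, and it is dense because it holds for weighted curves that cross $\beta$. So generic laminations are dense. For generic $\lambda$, put $r_\lambda(\beta)=i(\hat\lambda,\hat\beta)/i(\lambda,\beta)$. If $\{\beta,\gamma\}$ is a multi-curve, then \eqref{eq:limits} shows that $\mu(X,\beta+\gamma)$ is proportional to $r_\lambda(\beta)\hat\beta+r_\lambda(\gamma)\hat\gamma$. So $r_\lambda(\beta)/r_\lambda(\gamma)$ does not depend on $\lambda$. By connectedness of the curve graph, all the functions $r_\lambda$ are multiples of one positive function $r$.

Thus the vectors $(i(\hat\lambda,\hat\beta))_\beta$ and $(r(\beta)\,i(\lambda,\beta))_\beta$ are proportional for generic $\lambda$, and by continuity for all $\lambda\neq0$. Neither is zero. We define $\Phi\lambda$ to be the multiple of $\hat\lambda$ for which
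\[
i(\Phi\lambda,\hat\beta)=r(\beta)\,i(\lambda,\beta)\qquad\text{for all curves }\beta.
\]
This map is continuous and homogeneous. Write $\Phi\beta=r'(\beta)\hat\beta$. Then $i(\Phi\alpha,\Phi\beta)=r(\beta)r'(\beta)\,i(\alpha,\beta)$. By symmetry, $rr'$ takes the same value on crossing curves, so it is a constant $D$. By density this gives (a).

For $\phi\in\Gamma$ we have $\Phi(\phi\lambda)=e(\lambda)\,\rho(\phi)\Phi\lambda$ for some $e(\lambda)>0$. By (a), $e(\lambda)e(\eta)=1$ whenever $\lambda$ and $\eta$ cross. Taking three pairwise crossing laminations gives $e=1$, so $\Phi$ is equivariant. Now apply \eqref{eq:limits} with $\lambda$ generic and $\hat\lambda=\Phi\lambda$. It shows that $\Phi$ is linear on $\bR^P_{\geq0}$ and that $\Phi\alpha=r(\alpha)\hat\alpha$. Hence $r=r'$ and $\Phi\alpha=\sqrt D\,\hat\alpha$.

The function $\ell_{\Phi\lambda}(Y(X,\lambda))/\ell_\lambda(X)$ is a constant by (F5). Scaling $\Phi$ changes this constant linearly and changes $D$ quadratically. So we can arrange that
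\begin{equation}\label{eq:total}
\ell_{\Phi\lambda}(Y(X,\lambda))=D\,\ell_\lambda(X).
\end{equation}
Put $d_b=\sqrt D\,w_b/n_b$. Then (b) follows from \eqref{eq:star} and the normalization of $\hat\alpha$.

For (c), by continuity we may take $\lambda=\sum_\alpha j_\alpha\ell_\alpha(X)\alpha$, where the $j_\alpha$ are positive multiples of $m$. Then $T^j$ preserves the orbit of $(X,\lambda)$. Write $Y=Y(X,\lambda)$. By Lemma \ref{lem:periodic},
\[
\sum_{\alpha\in P}\sum_{b\in\Psi(\alpha)}j_\alpha n_b\,\ell_b(Y)\,b
\quad\text{is proportional to}\quad
\Phi\lambda=\sum_{\alpha\in P}\sum_{b\in\Psi(\alpha)}j_\alpha n_bd_b\,\ell_\alpha(X)\,b.
\]
So the ratio $\ell_b(Y)/(d_b\ell_\alpha(X))$ is the same for all $\alpha$ and $b$. By (b) and \eqref{eq:total} it equals $1$.

Finally, (b) and (c) show that $\rho(T_\alpha^m)$ acts on $Y(X,\lambda)$ as the twist along $m\ell_\alpha(X)\Phi\alpha$. So (d) holds for $v$ in the subgroup \eqref{eq:kronecker}. It is a closed condition on $(\lambda,v)$ by (F2), so it holds in general.
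\end{proof}

\section{Drifting past the twist tori}

A priori the surfaces $Y(X,\lambda)$ depend on $\lambda$ in an arbitrary continuous way. In this section we extract from them a single surface $G(X)$.

\begin{proposition}\label{prop:G}
There is a unique map $G\colon\cT(S)\to\cT(W)$ such that, for every curve $\alpha$, the surfaces $Y(X,\alpha)$ and $G(X)$ differ by a twist along an element of $\bR^{\Psi(\alpha)}$. It is continuous and equivariant, and for all $\lambda\in\ml(S)$ and $t\in\bR$,
\begin{equation}\label{eq:G}
G(\Eq_{t\lambda}X)=\Eq_{t\Phi\lambda}G(X),\qquad\ell_{\Phi\lambda}(G(X))=D\,\ell_\lambda(X).
\end{equation}
\end{proposition}

Fix a multi-curve $P=\{\beta,\gamma\}$ with two elements, and put $\Psi(P)=\Psi(\beta)\cup\Psi(\gamma)$. As in Section \ref{sec:prelim}, take coordinates $(z,\tau)$ on $\cT(S)$ adapted to $P$ and $(z',\tau')$ on $\cT(W)$ adapted to $\Psi(P)$. For $A\in\bR_{>0}^P$ define
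\[
\lambda_A(z)=\sum_{\alpha\in P}\frac{A_\alpha}{\ell_\alpha(z)}\,\alpha,\qquad
\Theta_A(z)=z'\big(Y((z,\tau),\lambda_A(z))\big).
\]
By Proposition \ref{prop:Phi}(d), $\Theta_A(z)$ does not depend on $\tau$. We will show that it does not depend on $A$ either.

Let $\eta$ be the image of $\beta$ under a large power of $\phi_0$. Then $\Psi(\eta)$ fills $W$ together with either of $\Psi(\beta)$ and $\Psi(\gamma)$. It follows that $\eta$ crosses both $\beta$ and $\gamma$, and that $\eta$ and $P$ fill $S$. The Hamiltonian vector fields of $H^\pm_\eta$ and $H^\pm_{\Phi\eta}$ project to vector fields $\xi_\pm$ and $\xi_\pm'$ on the spaces of the coordinates $z$ and $z'$.

\begin{lemma}\label{lem:drift}
For either sign, $\Theta_A$ sends the parametrized integral curves of $\xi_\pm$ to those of $\xi_\pm'$.
\end{lemma}

\begin{proof}
Define $y\in\bR^P$ by $y_\alpha=\pm A_\alpha/i(\eta,\alpha)$. We first observe that if $X_k=(z_k,\tau_k)$ with $z_k\to z$ and $\tau_k/k\to y$, then
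\begin{equation}\label{eq:escape}
z'(Y(X_k,\eta))\to\Theta_A(z)\quad\text{and}\quad\pm\tau'_b(Y(X_k,\eta))\to\infty\ \text{ for all }b\in\Psi(P).
\end{equation}
Indeed, choose $j_k\in m\bZ^P$ so that $T^{-j_k}X_k$ stays in a compact set. Then $(j_k)_\alpha/k\to y_\alpha/\ell_\alpha(z)$, so $T^{-j_k}\eta/k\to\lambda_A(z)$ by (F4). Now \eqref{eq:escape} follows from
\[
Y(X_k,\eta)=\rho(T^{j_k})\,Y(T^{-j_k}X_k,T^{-j_k}\eta),
\]
because $\rho(T^{j_k})$ is a multi-twist along $\Psi(P)$ whose exponents all tend to $\pm\infty$.

Let $z(t)$, for $|t|\leq\varepsilon$, be an integral curve of $\xi_\pm$. Put
\[
X_k(t)=\Eq_{t\eta}(z(0),ky),\qquad Y_k(t)=Y(X_k(t),\eta).
\]
By (F1) and Lemma \ref{lem:expansion}, $X_k(t)=(z(t)+o(1),\,ky+O(1))$ uniformly in $t$. Applying \eqref{eq:escape} along convergent sequences of times, we find that
\[
z'(Y_k(t))\to\Theta_A(z(t))\quad\text{and}\quad\pm\tau_b'(Y_k(t))\to\infty,\qquad\text{uniformly in }t.
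\]

Since $F$ sends orbits into orbits, $Y_k(t)=\Eq_{s_k(t)\Phi\eta}Y_k(0)$ for a continuous function $s_k$ with $s_k(0)=0$. So the image of $Y_k$ is an arc of an earthquake path. By Lemma \ref{lem:expansion}, along this whole arc we have
\begin{equation}\label{eq:ode}
\frac{dz'}{ds}=\xi'_\pm(z')+o(1),
\end{equation}
where $s$ is the earthquake parameter. In particular, for $b\in\Psi(\beta)$,
\[
\frac{d\ell_b}{ds}=\mp i(b,\Phi\eta)+o(1)=\mp d_b\,i(\beta,\eta)+o(1).
\]
On the other hand, Proposition \ref{prop:Phi}(c) gives
\[
\ell_b(Y_k(t))-\ell_b(Y_k(0))\to d_b\big(\ell_\beta(z(t))-\ell_\beta(z(0))\big)=\mp d_b\,i(\beta,\eta)\,t.
\]
Therefore $s_k(t)\to t$. Passing to the limit in \eqref{eq:ode} shows that $\Theta_A(z(t))$ is an integral curve of $\xi'_\pm$.
\end{proof}

The next lemma uses the two directions of drift together.

\begin{lemma}\label{lem:compatible}
For every $X$, the surfaces $Y(X,\beta)$ and $Y(X,\gamma)$ differ by a twist along an element of $\bR^{\Psi(P)}$.
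\end{lemma}

\begin{proof}
We have $H_\eta^++H_\eta^-=2\Lambda_\eta$. So the zeros of $\xi_++\xi_-$ are the critical points of $\Lambda_\eta$ on the level sets of $(\ell_\beta,\ell_\gamma)$. In the same way, the zeros of $\xi'_++\xi'_-$ are the critical points of $\Lambda_{\Phi\eta}$ on the level sets of $(\ell_b)_{b\in\Psi(P)}$.

Fix a level set of $(\ell_\beta,\ell_\gamma)$, and let $z_0$ be the critical point given by Lemma \ref{lem:critical}. By Lemma \ref{lem:drift} and (F7), $\Theta_A(z_0)$ is a zero of $\xi_+'+\xi_-'$. By Proposition \ref{prop:Phi}(c), the level set containing it does not depend on $A$. By the uniqueness in Lemma \ref{lem:critical}, neither does $\Theta_A(z_0)$.

Let $\delta$ be a curve that does not cross $P$. The twist flows along $\delta$ and $\Phi\delta$ descend to the spaces of the coordinates $z$ and $z'$, and by Proposition \ref{prop:Phi}(d) every $\Theta_A$ intertwines them. By (F6), $\Theta_A$ is independent of $A$ on the whole level set. Letting $A$ tend to $(1,0)$ and to $(0,1)$ gives $z'(Y(X,\beta))=z'(Y(X,\gamma))$.
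\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
Now let $P$ be a pants decomposition of $S$, and take Fenchel--Nielsen coordinates on $\cT(W)$ adapted to $\bigcup_{\alpha\in P}\Psi(\alpha)$. By Lemma \ref{lem:compatible}, the surfaces $Y(X,\alpha)$ with $\alpha\in P$ differ only in their twists along this multi-curve. Moreover, for $b\in\Psi(\beta)$, the twist of $Y(X,\alpha)$ along $b$ is the same for all $\alpha\in P-\{\beta\}$. So there is a surface $G_P(X)$ that, for each $\alpha\in P$, differs from $Y(X,\alpha)$ only by a twist along $\Psi(\alpha)$. It depends continuously on $X$.

Any two of these conditions determine $G_P(X)$, because the sets $\Psi(\alpha)$ are disjoint. Pants decompositions that are related by an elementary move share $3g-4\geq2$ curves, and the pants graph is connected \cite{HT80}. So $G=G_P$ does not depend on $P$. It is unique, and hence equivariant.

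If $\lambda$ is a weighted curve, choose $P$ containing it. Then \eqref{eq:G} follows from parts (b), (c), and (d) of Proposition \ref{prop:Phi}. The general case follows by continuity.
\end{proof}

\section{From earthquakes to coverings}

In this section we identify $W$, $\Phi$, and $G$.

\begin{proposition}\label{prop:cover}
We have $W=S_h$, and there is an orbifold covering $p\colon S_h\to O_g$ with $\Phi\lambda=p^*\lambda$ and $G(X)=p^*X$ for all $\lambda$ and $X$.
\end{proposition}

We will deduce this from the following result \cite[Theorem 1.1 and Corollary 1.2]{BS}. Let $B\subset O_g$ be the set of cone points, so $B$ is empty if $g\geq3$. We view $\cT_g$ as the Teichm\"uller space of the surface underlying $O_g$, marked at $B$.

\begin{theorem}[Benirschke--Serv\'an]\label{theo:BS}
Let $I$ be a holomorphic isometric embedding, for the Teichm\"uller metrics, of $\cT_g$ into the Teichm\"uller space of a closed surface $Z$ with marked points. Then there is a topological branched covering $p\colon Z\to O_g$ such that $I$ sends the class of every complex structure to the class of its pullback under $p$.
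\end{theorem}

The first three lemmas below construct such an embedding.

\begin{lemma}\label{lem:fill}
If $\lambda$ and $\eta$ fill $S$, then $\Phi\lambda$ and $\Phi\eta$ fill $W$.
\end{lemma}

\begin{proof}
Let $X$ be the critical point of $\ell_\lambda+\ell_\eta$. By (F1), (F7), and \eqref{eq:G}, the surface $G(X)$ is a critical point of $\ell_{\Phi\lambda}+\ell_{\Phi\eta}$ on $\cT(W)$.

Suppose that some minimal lamination crosses neither $\Phi\lambda$ nor $\Phi\eta$. It cannot fill $W$, since $\Phi\lambda$ and $\Phi\eta$ cross. So some curve $c$ of $W$ crosses neither of them. Cut $G(X)$ along $c$, creating boundary components $c_1$ and $c_2$. For $j=1,2$, choose an essential simple geodesic arc with both endpoints on $c_j$. Such arcs fill the cut surface, and $\Phi\lambda$ is not a multiple of $c$, so we can arrange that one of the two arcs crosses $\Phi\lambda$.

Consider the infinitesimal strip deformation along such an arc \cite{Thu98,DGK16}. It increases the length of every lamination or boundary component that meets the arc at a positive rate, and it preserves the lengths of the others. A positive combination of the two deformations lengthens $c_1$ and $c_2$ equally and preserves the lengths of $\partial W$. After regluing, we get a tangent vector to $\cT(W)$ along which $\ell_{\Phi\lambda}+\ell_{\Phi\eta}$ has positive derivative. This is a contradiction.
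\end{proof}

Let $Z$ be the closed surface obtained by collapsing each boundary component of $W$ to a marked point. Let $\qt(S)$ and $\qt(Z)$ be the bundles of non-zero integrable holomorphic quadratic differentials over the corresponding Teichm\"uller spaces. Taking horizontal and vertical foliations identifies each bundle homeomorphically with the space of filling pairs of measured laminations \cite{GM91}. By Lemma \ref{lem:fill}, applying $\Phi$ to both foliations defines a continuous map
\[
\sQ\colon\qt(S)\to\qt(Z).
\]
It multiplies areas by $D$. It commutes with positive scaling, and with $q\mapsto-q$, which exchanges the two foliations.

The next proof recovers the horocycle flow as a rescaled limit of earthquakes, in the spirit of Papadopoulos \cite{Pap91}.

\begin{lemma}\label{lem:SL2}
The map $\sQ$ is $\mathrm{SL}(2,\bR)$-equivariant.
\end{lemma}

\begin{proof}
Let $u_t$ be the horocycle flow that preserves horizontal foliations. We choose the sign of $t$ so that a full positive shear of a horizontal cylinder acts as the Dehn twist about its core. Since $\sQ$ commutes with $q\mapsto-q$, it suffices to show that it commutes with $u_t$. Let $V_t(q)$ be the vertical foliation of $u_tq$. We must show that $\Phi V_t(q)=V_t(\sQ q)$.

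We use the following characterization. Suppose that $u_{t_0}q=Tq$ for some $t_0>0$ and some mapping class $T$. Then $V_t(q)$ is the only family of measured laminations $\zeta_t$ such that
\begin{equation}\label{eq:char}
\zeta_0=V_0(q),\qquad\zeta_{t+t_0}=T\zeta_t,\qquad t\mapsto i(c,\zeta_t)\text{ is convex for every curve }c.
\end{equation}
Indeed, summing over the segments of a flat geodesic representative of $c$ shows that $i(c,V_t(q))$ is a finite sum of absolute values of affine functions of $t$. So it is convex, and it is affine for large $t$. A convex function that agrees with it on $t_0\bZ$ agrees with it for all large $t$. Finitely many curves determine a measured lamination \cite{FLP}, so $\zeta_t=V_t(q)$ for all large $t$. By periodicity this holds for all $t$.

By continuity we may assume that the horizontal foliation of $q$ is a weighted curve $\lambda=a\beta$. Let $\eta=V_0(q)$ and $t_0=m\,i(\beta,\eta)/a$, so that $u_{t_0}q=T_\beta^mq$. By Proposition \ref{prop:Phi}(b), the horizontal cylinder of $\sQ q$ with core $b\in\Psi(\beta)$ has height $an_bd_b$ and circumference $d_b\,i(\beta,\eta)$. So $u_{t_0}\sQ q=\rho(T_\beta^m)\sQ q$.

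Fix $X\in\cT(S)$. Using (F3), choose laminations $\nu_k(t)$ with
\begin{equation}\label{eq:compose}
\Eq_{kt\lambda}\Eq_{k\eta}X=\Eq_{k\nu_k(t)}X.
\end{equation}
By \eqref{eq:growth}, $i(c,\nu_k(t))$ differs by at most $\ell_c(X)/k$ from $\frac1k\ell_c(\Eq_{kt\lambda}\Eq_{k\eta}X)$. As a function of $t$, the latter is convex and $i(c,\lambda)$-Lipschitz, and its value at $0$ tends to $i(c,\eta)$. So, along a subsequence, $\nu_k(t)$ converges for every $t$ to a lamination $\zeta_t$. We have $\zeta_0=\eta$, and every $i(c,\zeta_t)$ is convex. Since $m\ell_\beta(\Eq_{k\eta}X)=kt_0a+O(1)$, increasing $t$ by $t_0$ in \eqref{eq:compose} differs from applying $T_\beta^m$ by a bounded twist. Hence $\zeta_{t+t_0}=T_\beta^m\zeta_t$, and so $\zeta_t=V_t(q)$.

Applying $G$ to \eqref{eq:compose} gives $\Eq_{kt\Phi\lambda}\Eq_{k\Phi\eta}G(X)=\Eq_{k\Phi\nu_k(t)}G(X)$. The same estimate now shows that $i(c,\Phi\zeta_t)$ is convex for every curve $c$ of $W$. By the equivariance of $\Phi$, the family $\Phi\zeta_t$ satisfies \eqref{eq:char} for $\sQ q$. So $\Phi\zeta_t=V_t(\sQ q)$.
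\end{proof}

\begin{lemma}\label{lem:holo}
The map $\sQ$ is holomorphic.
\end{lemma}

\begin{proof}
Let $\mathcal P\subset\qt(S)$ be the principal stratum. It is the complement of a proper analytic subset, so it is connected. Let $n$ be the largest dimension of a stratum that meets $\sQ(\mathcal P)$. The union $N\subset\qt(Z)$ of the strata of dimension less than $n$ is a closed analytic set. Let $U=\mathcal P-\sQ^{-1}(N)$. This set is open and non-empty, and near each of its points $\sQ$ takes values in one stratum.

Near a point of $U$ and near its image, use period coordinates given by triangulations by saddle connections. The real parts of the periods determine the vertical foliation. Conversely, they are constant along any path in the chart on which the vertical foliation is constant. This is because their absolute values are transverse distances between singular or marked leaves, and so lie in a countable set determined by the foliation. The same statements hold for imaginary parts and horizontal foliations. Hence, for $x$ and $y$ in small balls,
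\[
\sQ(x+iy)=\varphi_1(x)+i\varphi_2(y).
\]
By Lemma \ref{lem:SL2}, $\varphi_1(x+ty)=\varphi_1(x)+t\varphi_2(y)$ for small $t$. Letting $y$ run through a basis contained in its ball, we see that $\varphi_1$ is locally affine. The same identity then shows that $\varphi_2$ is its linear part. So $\sQ$ is holomorphic on $U$.

Let $q\in\mathcal P$ lie in the closure of $U$, and let $U'$ be a small connected neighborhood of $q$. Near $\sQ q$, the set $N$ is the common zero set of finitely many holomorphic functions. For one of them, say $\chi$, the continuous function $\chi\circ\sQ$ is not identically zero on $U'$. It is holomorphic where it does not vanish, since such points lie in $U$. By Rad\'o's theorem it is holomorphic on $U'$. So $U'-U$ lies in a proper analytic subset of $U'$. Thus $U$ is dense in $U'$, and $\sQ$ is holomorphic on $U'$ by Riemann's extension theorem. It follows that the closure of $U$ in $\mathcal P$ is open, and hence that $\sQ$ is holomorphic on all of $\mathcal P$. One more application of Riemann's theorem finishes the proof.
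\end{proof}

We need one more consequence of hyperbolic geometry, to control the branching.

\begin{lemma}\label{lem:weight}
For every curve $\gamma$, the smallest weight in $\Phi\gamma$ is $1$.
\end{lemma}

\begin{proof}
Let $w$ be this weight, and let $\eta$ be a curve crossing $\gamma$. By \eqref{eq:G},
\[
\ell_{\Phi\eta}(\Eq_{t\Phi\gamma}G(X))=D\,\ell_\eta(\Eq_{t\gamma}X).
\]
Every curve of $\Psi(\gamma)$ crosses $\Psi(\eta)$, and vice versa. By Lemma \ref{lem:expansion}, as $t\to\infty$ the left side exceeds an affine function by an amount comparable to $e^{-wt}$. The right side exceeds an affine function by an amount comparable to $e^{-t}$. So $w=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
By Lemma \ref{lem:SL2}, $\sQ$ commutes with multiplication by $\bC^*$. On the fiber over $X\in\cT_g$, the Riemann surface underlying $\sQ q$ therefore defines a holomorphic map from a projective space to Teichm\"uller space. The latter is a bounded domain, so this map is constant. Thus $\sQ$ covers a holomorphic map $I$ of Teichm\"uller spaces. By Lemma \ref{lem:SL2}, $I$ sends unit speed Teichm\"uller geodesics to unit speed Teichm\"uller geodesics, so it is an isometric embedding. Let $p\colon Z\to O_g$ be given by Theorem \ref{theo:BS}.

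Take any complex structure on $O_g$ and any non-zero quadratic differential $q$ for it, with at most simple poles in $B$. A Teichm\"uller map in the direction of $q$ lifts under $p$ to a map with the same dilatation. The lift is extremal, because $I$ is isometric. By Teichm\"uller's uniqueness theorem, $\sQ q$ is a positive multiple of $p^*q$. Comparing areas, we get
\[
\sQ q=\kappa^2p^*q,\qquad\text{and hence}\qquad\Phi=\kappa\,p^*,
\]
for a constant $\kappa>0$.

Choose $q$ with simple zeros and with a pole at every point of $B$. Moving $q$ by an isotopy that fixes $B$ does not change $\sQ q$. Let $x\notin B$. Start with the zeros of $q$ away from $x$ and from the branch values of $p$, and then move exactly one zero to $x$. If $x$ were a branch value, the number of distinct zeros of $p^*q$ would drop. If $x$ were the image of a marked point, the order of $p^*q$ at that point would change. So all branch values and all images of marked points lie in $B$. Also, every unmarked point over $B$ is a ramification point, since otherwise $p^*q$ would have a pole there.

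If $g\geq3$, then $B$ is empty. So $W=Z=S_h$ and $p$ is unbranched. All weights in $p^*\gamma$ equal $1$, so $\kappa=1$ by Lemma \ref{lem:weight}.

Let $g=2$. Let $\Delta\subset O_2$ be a disc containing $j$ points of $B$. Let $\Delta'$ be a component of $p^{-1}(\Delta)$, of degree $d$, with its marked points removed. Then
\begin{equation}\label{eq:euler}
\chi(\Delta')=d(1-j)+\#(\Delta'\cap p^{-1}(B))\leq d\,(1-j/2).
\end{equation}
Equality holds exactly when all points over $B$ in this component are unmarked and have ramification index $2$.

A separating curve $\gamma$ of $S_2$ descends to a curve of weight $1$ with three points of $B$ on each side. By \eqref{eq:euler}, its preimages are essential, non-peripheral, and pairwise non-isotopic in $W$. So all weights in $\Phi\gamma$ equal $\kappa$, and $\kappa=1$. A non-separating curve $\gamma$ descends to $\frac12\partial\Delta$, where $\Delta$ contains two points of $B$, and every such disc arises in this way. The components over the complement of $\Delta$ have negative Euler characteristic. If a component over $\Delta$ also did, then its boundary curves would have weight $\frac12$ in $\Phi\gamma$, contradicting Lemma \ref{lem:weight}. So equality holds in \eqref{eq:euler} whenever $j=2$. It follows that $W=Z=S_h$ and that $p$ is an orbifold covering.

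Finally, both $G$ and $X\mapsto p^*X$ intertwine $\Eq_{t\lambda}$ with $\Eq_{t\Phi\lambda}$. Let $\lambda$ and $\eta$ fill. By (F7), both maps send the critical point of $\ell_\lambda+\ell_\eta$ to the unique critical point of $\ell_{\Phi\lambda}+\ell_{\Phi\eta}$. So they agree at one point, and by (F3) they agree everywhere.
\end{proof}

\section{Ruling out relative twists}

By Propositions \ref{prop:G} and \ref{prop:cover}, for every curve $\beta$ we can write
\[
Y(X,\beta)=\Eq_{v(X,\beta)}\,p^*X,\qquad v(X,\beta)\in\bR^{\Psi(\beta)}.
\]
In this section we show that this twist is an earthquake along $p^*\beta$. We then prove the results stated in the introduction.

\begin{proposition}\label{prop:relative}
If $\beta$ is non-separating, then $v(X,\beta)\in\bR\,p^*\beta$ for every $X$.
\end{proposition}

If $g=2$, choose a finite covering $p'$ of $S_h$ such that $p\circ p'$ factors through $S_2$. Composing $F$ with the pullback under $p'$ replaces $G$ and $v$ by their pullbacks, and it suffices to prove the proposition for the composition. So we may assume that $p$ is an unbranched covering of $S$. Then $\Psi(\beta)$ is the set of components of $p^{-1}(\beta)$, the number $d_b$ is the degree of $b$ over $\beta$, and $n_b=1/d_b$.

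We regard $v(X,\beta)$ as a locally constant function on $p^{-1}(\beta)$, so that the multiples of $p^*\beta$ are the constant functions. Subtract from it its mean over a fiber of $p$. By Proposition \ref{prop:Phi}(d) and (F6), the result depends only on $\beta$ and $\ell=\ell_\beta(X)$. We call it $\bar v_\beta(\ell)$.

Let $\beta$ and $\eta$ be curves that meet exactly once, and let $\Omega$ be the fiber of $p$ over their intersection point. By restriction, $\bR^{\Psi(\beta)}$ and $\bR^{\Psi(\eta)}$ become subspaces of the Euclidean space $\bR^\Omega$. The orthogonal projection $\Pi$ from the second to the first is
\[
(\Pi v)(b)=\frac1{d_b}\sum_{c\in\Psi(\eta)}i(b,c)\,v(c).
\]
It preserves constants and means.

\begin{lemma}\label{lem:average}
For every $\ell>0$ we have $\ell\,\bar v_\beta(\ell)=\lim_{L\to\infty}L\,\Pi\bar v_\eta(L)$.
\end{lemma}

\begin{proof}
Choose a curve $\delta\neq\beta$ that is disjoint from $\beta$ and meets $\eta$ once. Fix $X_0$ with $\ell_\beta(X_0)=\ell$, and put $X_s=\Eq_{s\beta+t(s)\delta}X_0$, where $t(s)$ is chosen to minimize $\ell_\eta(X_s)$. By \eqref{eq:trace}, the function $\cosh(\ell_\eta/2)$ on $\Eq_{s\beta+t\delta}X_0$ is a positive combination of the four terms $e^{(\pm s\pm t)/2}$. So $t(s)$ is continuous and bounded, and $L(s)=\ell_\eta(X_s)$ is continuous with $L(s)=s+O(1)$ as $s\to\infty$. By (F2), $\delta$ and $\eta$ are orthogonal on $X_s$.

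Choose $k=k(s)\in m\bZ$ with $k\ell=s+O(1)$. Put
\[
\psi_s=\rho(T_\beta^{-k}),\qquad v_s=v(X_s,\eta),\qquad Y_s=Y(X_s,\eta)=\Eq_{v_s}p^*X_s.
\]
Every sequence $s\to\infty$ has a subsequence along which $T_\beta^{-k}X_s$ converges to some $X$, and then $\ell_\beta(X)=\ell$. We work along such a subsequence. By equivariance and continuity,
\begin{equation}\label{eq:two}
\psi_s\,p^*X_s\to p^*X,\qquad\psi_sY_s\to Y(X,\beta)=\Eq_{v(X,\beta)}\,p^*X.
\end{equation}

We first show that $v_s\to0$. Let $\delta'$ be a component of $p^{-1}(\delta)$. It is disjoint from $\Psi(\beta)$, so \eqref{eq:two} gives $\ell_{\delta'}(Y_s)\to\ell_{\delta'}(p^*X_0)$. On $p^*X_s$, the curve $\delta'$ meets curves $c_1,\dots,c_r\in\Psi(\eta)$ orthogonally, at points that are spaced $\ell_\delta(X_0)$ apart. Applying \eqref{eq:trace} to $\delta'$ and the multi-curve $\Psi(\eta)$ gives
\[
2\cosh\frac{\ell_{\delta'}(Y_s)}2-2\cosh\frac{\ell_{\delta'}(p^*X_0)}2
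=\sum_\epsilon C_\epsilon\Big(\cosh\Big(\frac12\sum_j\epsilon_jv_s(c_j)\Big)-1\Big),
\]
where the $C_\epsilon>0$ do not depend on $s$. So every signed sum $\sum_j\epsilon_jv_s(c_j)$ tends to zero, and hence every $v_s(c_j)$ does. Each curve of $\Psi(\eta)$ meets some $\delta'$, so $v_s\to0$.

Now use coordinates $(z,\tau)$ on $\cT_h$ adapted to $\Psi(\beta)$. At $p^*X_s$, the coordinates $z$ stay in a compact set and $\tau_b=s+O(1)$. The surface $Y_s$ is the image of $p^*X_s$ under the time one Hamiltonian flow of $\sum_cv_s(c)\ell_c$. By Lemma \ref{lem:expansion}, this flow changes every coordinate by $o(1)$, and it changes $\ell_b$ by
\[
-\sum_{c\in\Psi(\eta)}i(b,c)\,v_s(c)+O(e^{-s}).
\]
The map $\psi_s$ replaces $\tau_b$ by $\tau_b-k\ell_b/d_b$. Since $ke^{-s}\to0$, we get
\[
\tau_b(\psi_sY_s)-\tau_b(\psi_s\,p^*X_s)=k\,(\Pi v_s)(b)+o(1).
\]
By \eqref{eq:two}, it follows that $k\,\Pi v_s\to v(X,\beta)$. Subtracting means and using $k\ell/L(s)\to1$ gives $L(s)\,\Pi\bar v_\eta(L(s))\to\ell\,\bar v_\beta(\ell)$. This limit does not depend on the subsequence, and $L(s)$ takes all large values. The lemma follows.
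\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relative}]
By Lemma \ref{lem:average}, for every non-separating $\beta$ the vector $y_\beta=\ell\,\bar v_\beta(\ell)$ does not depend on $\ell$. If $\beta$ and $\eta$ meet once, the lemma then says that $y_\beta=\Pi y_\eta$. So $\|y_\beta\|\leq\|y_\eta\|$ in $\bR^\Omega$, and by symmetry the norms are equal. Since $\Pi$ is an orthogonal projection, $y_\beta=y_\eta$ in $\bR^\Omega$. In other words, $y_\beta(b)=y_\eta(c)$ whenever $b\in\Psi(\beta)$ meets $c\in\Psi(\eta)$.

Extend $\beta$ to a chain $\beta_1,\dots,\beta_{2g}$, in which consecutive curves meet once and all other pairs are disjoint. The complement of the chain is a disc, so the preimage of the chain is connected. Hence all the values $y_{\beta_j}(b)$ are equal. Since $y_\beta$ has mean zero, it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The two alternatives are clearly exclusive. Suppose that (1) fails. By Proposition \ref{prop:dichotomy}, the results of the later sections apply. If we composed $F$ with an orientation reversing mapping class in Proposition \ref{prop:Phi}, we absorb it into $p$. By Propositions \ref{prop:cover} and \ref{prop:relative}, the points $F(x)$ and $p^*x$ lie on the same orbit whenever $x=(X,\beta)$ with $\beta$ non-separating. Such points are dense. By (F2), $F(x)=E_{\sigma(x)}(p^*x)$ for all $x$, for a unique and continuous function $\sigma$. Since $F$, $G$, and $\Phi$ are $\rho$-equivariant, $\sigma$ is $\Gamma$-invariant.
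\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semi}]
The twist $T_\beta^m$ translates the orbit of $(X,\beta)$ by time $m\ell_\beta(X)^2$. If $F$ took values in a single orbit, then $\rho(T_\beta^m)$ would translate that orbit by $cm\ell_\beta(X)^2$ for every $X$, which is absurd. So $F(x)=E_{\sigma(x)}(p^*x)$. Let $c_0=\pm(h-1)/(g-1)$ be the factor by which $p^*$ scales time. Then
\begin{equation}\label{eq:cocycle}
\sigma(E_tx)-\sigma(x)=(c-c_0)\,t.
\end{equation}
The left side is periodic in $t$ when $x=(X,\beta)$, so $c=c_0$. Then $\sigma$ is constant by (F5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:homeo} and Corollary \ref{cor:normalizer}]
Let $M$ be the image of $\mcg_g$ in the homeomorphism group of $\pt_g$. By Proposition \ref{prop:lift} below, $F$ lifts to a homeomorphism $\widehat F$ that normalizes $M$. A torsion free subgroup of finite index in $\mcg_g$ embeds in $M$, so $\widehat F$ is equivariant in the sense required of an orbit map. The image under $\widehat F$ of an orbit projects to a countable connected subset of the orbit space, which must be a point. So $\widehat F$ is an orbit map.

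Apply Theorem \ref{theo:main} with $h=g$. The covering $p$ is a homeomorphism if $g\geq3$. If $g=2$, it is a homeomorphism followed by the hyperelliptic quotient map. Hence $\widehat F(x)=E_{\sigma(x)}(\psi x)$ for a mapping class $\psi$ that may reverse orientation. The group $M$ acts faithfully on $\pml(S)$, so $\widehat F$ and $\psi$ induce the same automorphism of $M$. Therefore $\sigma$ is $M$-invariant. Since $\psi$ induces either the identity or $J$ on $\pum_g$, this proves the theorem.

Suppose in addition that $F\circ E_t=E_{ct}\circ F$. The flow on $\pum_g$ has discrete stabilizers, so \eqref{eq:cocycle} holds with $c_0=\pm1$ by continuity in $t$. As before, $\sigma$ is constant. This proves the corollary.
\end{proof}

\appendix

\section{Lifting homeomorphisms}\label{app:lift}

In this appendix we show that the topology of $\pum_g$ determines its orbifold structure. Some care is needed because, by the double suspension theorem, a singular point of an orbifold can have a Euclidean neighborhood. As above, $M$ is the image of $\mcg_g$ in the homeomorphism group of $\pt_g$.

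\begin{proposition}\label{prop:lift}
Every homeomorphism of $\pum_g$ lifts to a homeomorphism of $\pt_g$ that normalizes $M$.
\end{proposition}

\begin{proof}
By \cite{HM79}, $\pt_g$ is equivariantly homeomorphic to the bundle of rays in the cotangent bundle of $\cT_g$. This is a simply connected manifold on which $M$ acts smoothly. Suppose that a non-trivial finite group $K\subset M$ fixes a point over $X\in\cT_g$. Let $V$ be the invariant complement of the $K$-fixed subspace of $T_X\cT_g$. It has complex dimension $k\geq1$. The normal representation of the fixed set of $K$ in the bundle is $V\oplus V^*$, which has real dimension $4k$. So the points with non-trivial stabilizer form a locally finite union of submanifolds of codimension at least $4$. Their complement $U$ is connected and simply connected.

We claim that the complement of $U/M$ in $\pum_g$ is the closure of the set of points with no Euclidean neighborhood. Among the points with non-trivial stabilizer, those at which the order of the stabilizer is locally minimal are dense. At such a point, the stabilizer $K$ acts freely on the unit sphere $S^{4k-1}$ of $V\oplus V^*$. The quotient is locally the product of a Euclidean space and the cone over $S^{4k-1}/K$. The group $K$ also acts freely on the sphere $S^{2k-1}\subset V$, so its cohomology has period $2k$, and $H_{2k-1}(K;\bZ)\cong\bZ/|K|$ \cite[\S VI.9]{Bro82}. Since $2k-1<4k-1$, this group is also $H_{2k-1}(S^{4k-1}/K;\bZ)$. So the local homology of the quotient has torsion, which proves the claim.

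Every homeomorphism $F$ of $\pum_g$ therefore preserves $U/M$. Since $U$ is the universal cover of $U/M$, the restriction of $F$ lifts to a homeomorphism $\widehat F$ of $U$ that normalizes $M$.

Let $x\notin U$, and let $\bar x$ be its image in $\pum_g$. The preimage of a small neighborhood of $F(\bar x)$ is a disjoint union of small neighborhoods of the points over $F(\bar x)$. A small ball about $x$ meets $U$ in a connected set, which $\widehat F$ sends into just one of these neighborhoods. So $\widehat F$ extends continuously to $\pt_g$. The same is true of its inverse, so the extension is a homeomorphism.
\end{proof}

\end{document}
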